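\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\FF{{\mathbb F}}
\def\A{\mathcal{A}}
\def\Y{\mathcal{Y}}
\def\p{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Points on quartic surfaces]{The number of points on a quartic surface over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

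\begin{abstract}
We study the analog for quartic surfaces of Serre's question on the possible numbers of points on a smooth cubic surface over $\FF_q$. For odd $q$ we answer it for all but $O(q^{5/8})$ of the $42q+1$ integers allowed by the Weil bounds. Apart from a divisibility condition at the characteristic, the only restrictions for large $q$ are gaps near the two bounds. We locate these gaps and show that they extend to distance asymptotic to $(144q^3)^{1/4}$ from the upper bound and $(288q^3)^{1/4}$ from the lower bound.
\end{abstract}

\maketitle

\section{Introduction}
We fix an odd prime $p$ and a power $q=p^n$. For a $K3$ surface $X$ over $\FF_q$ define the integer $a(X)$ by
\[|X(\FF_q)|=1+a(X)+q^2.\]
Let $\A(q)$ be the set of the numbers $a(X)$, where $X$ runs through the smooth quartic surfaces in $\PP^3$ over $\FF_q$. Our aim is to describe this set.

A smooth cubic surface has $1+tq+q^2$ points, where $t$ is one of nine integers. Serre~\cite{Se} asked which of them occur over a given field, and the answer was completed by Banwait, Fit\'e, and Loughran~\cite{BFL}. Rybakov~\cite{Ry} raised the same question for quartics and judged it very difficult. He turned instead to supersingular $K3$ surfaces, and realized a number of even values of $a(X)/q$ on generalized Kummer surfaces.

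Several results are known for general $K3$ surfaces. Kedlaya and Sutherland~\cite{KS} listed the zeta functions of all smooth quartics over $\FF_2$. Taelman~\cite{Ta16} and Ito~\cite{Ito} constructed $K3$ surfaces with a given transcendental $L$-function, but only after an extension of the base field, and this loses the number of points. Later Taelman~\cite{Ta20} described ordinary $K3$ surfaces over $\FF_q$ by lattices with an endomorphism, assuming potential semistable reduction. Elsenhans and Jahnel~\cite{EJ}, and recently Auel and Shaikh~\cite{AS}, deduced restrictions on zeta functions from the Artin--Tate formula. Brandhorst and Takada~\cite{BT}, and independently Auel, Engel, Kedlaya, and Shaikh~\cite{AEKS}, proved that a $K3$ surface without points over $\FF_q$ exists exactly when $q\leq 11$.

The Weil bounds and the shape of the Newton polygon suggest the following definition.

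\begin{deff}
An integer $a$ is \emph{admissible} if $-20q\leq a\leq 22q$, and either $p\nmid a$ or $q\mid a^2$.
\end{deff}

If $q=p$, the second condition always holds. One might expect that, as for cubics, every admissible value occurs once $q$ is large. This is true in the middle of the interval and false near its ends.

\begin{thm}\label{main1}
Every element of $\A(q)$ is admissible. For all sufficiently large odd $q$ the following statements hold.
\begin{enumerate}
\item The set $\A(q)$ contains every admissible integer $a$ such that
\[-20q+(288q^3)^{1/4}+q^{7/10}\leq a\leq 22q-(144q^3)^{1/4}-q^{7/10}.\]
\item The constants $288$ and $144$ are sharp: within $O(\sqrt q)$ of each of the numbers $-20q+(288q^3)^{1/4}$ and $22q-(144q^3)^{1/4}$ there is an admissible integer that does not belong to $\A(q)$.
\item The number of admissible integers that do not belong to $\A(q)$ is
\[\frac{4(1+2^{1/4})}{\sqrt3}\Bigl(1-\frac1p\Bigr)q^{3/4}+O(q^{5/8}).\]
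\end{enumerate}
\end{thm}

Here and below all implied constants are absolute, and so is the bound hidden in the words ``sufficiently large''. For example, smooth quartics over $\FF_p$ have $42p-(5.05\ldots)p^{3/4}+O(p^{5/8})$ different numbers of points.

Theorem~\ref{main1} follows from a result that locates the individual gaps. For an admissible $a$ outside $[-19q,21q]$ put
\begin{equation}\label{bd}
(d,b)=\begin{cases}(1,\ 22q-a)&\text{if }a>21q,\\ (2,\ 20q+a)&\text{if }a<-19q.\end{cases}
\end{equation}
Thus $b$ is the distance from $a$ to the nearest Weil bound, and $0\leq b<q$. Define the interval
\[J(b)=\Bigl[\,16(4q-b),\ \frac{(12q-b)^3}{27q^2}\,\Bigr].\]

\begin{thm}\label{main2}
There is an absolute constant $C$ such that the following holds for every odd $q$ and every admissible $a$.
\begin{enumerate}
\item If $q>C$ and $-19q\leq a\leq 21q$, then $a\in\A(q)$.
\item If $a\in\A(q)$ lies outside $[-19q,21q]$, then $J(b)$ contains a number $dy^2$ with $y\in\ZZ$.
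\item Conversely, let $q>C$, and let $a$ lie outside $[-19q,21q]$. Put $\kappa=4/9$ if $q$ is a square and $p\mid a$, and $\kappa=3/8$ otherwise. If $J(b)$ contains a number $dy^2$ with $y\in\ZZ$ at distance at least $Cq^\kappa$ from both endpoints, then $a\in\A(q)$.
\end{enumerate}
\end{thm}

The gaps occur when $b$ has order $q^{3/4}$ or less. For $b$ of order $q^{3/4}$, both the length of $J(b)$ and the spacing of the numbers $dy^2$ have order $q^{1/2}$. Parts $(2)$ and $(3)$ leave $O(q^{5/8})$ integers undecided. A margin of order $q^{3/8}$ in part $(3)$ is necessary (Remark~\ref{margin}). We do not compute $C$, and we do not treat characteristic $2$.

The multiples of $q$ give the literal analog of the result for cubics.

\begin{corollary}\label{main3}
Let $q$ be sufficiently large and not a square, and let $t\in\ZZ$. A smooth quartic surface over $\FF_q$ with $1+tq+q^2$ points exists if and only if $-19\leq t\leq 21$. If $q$ is a large square, the same holds for all $t\neq 22$.
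\end{corollary}

The surfaces we construct have geometric Picard number $16$, so this does not settle the questions of~\cite{Ry} on supersingular surfaces.

Here is the plan of the paper. In Section~\ref{SecObs} we prove the necessary conditions. Near a Weil bound the transcendental part of the zeta function has degree at most $6$, and the number of points almost determines one of its special values. On the other hand, by the method of~\cite{EJ} this value is a square or twice a square.

In Section~\ref{SecRed} we attach a quartic over $\FF_q$ to a suitable isometry of the rational $K3$ lattice. This step adapts the method of Taelman~\cite{Ta16,Ta20}: we reduce a surface with complex multiplication modulo $p$.

In Section~\ref{SecIso} we construct the isometries. Isometries of even unimodular lattices with a given characteristic polynomial were studied by Gross and McMullen~\cite{GM} and by Bayer-Fluckiger and Taelman~\cite{BaT}. We also have to control a denominator $q$ and a very ample class. For this we use an explicit non-symmetric bilinear form, in the spirit of the Seifert matrices of knot theory~\cite{Le}. Section~\ref{SecTr} contains the proofs of the main theorems.

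\section{Preliminaries}
\subsection{Notation}
\begin{align*}
\ord_p:&\text{ the valuation of }\overline\QQ_p\text{ with }\ord_p(p)=1;\\
\breve\QQ_p:&\text{ the completion of the maximal unramified extension of }\QQ_p;\\
\bar X:&\text{ the base change of a variety $X$ over $\FF_q$ to }\overline\FF_p;\\
F:&\text{ the geometric Frobenius on }H^2(\bar X,\QQ_\ell(1)),\text{ where }\ell\neq p;\\
L^*,\ L_\ell:&\text{ the dual of a lattice $L$, and the completion }L\otimes\ZZ_\ell;\\
\langle m\rangle:&\text{ the lattice generated by one vector of square }m;\\
U:&\text{ the hyperbolic plane, that is, $\ZZ^2$ with }(x_1,x_2)^2=2x_1x_2.
\end{align*}
A \emph{$K3$ lattice} is an even unimodular lattice of signature $(3,19)$. We use~\cite{Hu} as a general reference on $K3$ surfaces.

\subsection{$K3$ surfaces over finite fields}
Let $X$ be a $K3$ surface over $\FF_q$. Then $a(X)=q\Tr F$, and the eigenvalues of $F$ have complex absolute value $1$. Write $\det(x-F)=f_{\rm alg}(x)f_{\rm tr}(x)$ with monic factors, where all roots of $f_{\rm alg}$ are roots of unity and no root of $f_{\rm tr}$ is.

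\begin{thm}\cite[Theorem 1]{Ta16}\label{slopes}
We have $qf_{\rm tr}\in\ZZ[x]$. If $f_{\rm tr}\neq1$, there is an integer $s\geq1$ such that $s$ roots of $f_{\rm tr}$ in $\overline\QQ_p$ have valuation $n/s$, another $s$ roots have valuation $-n/s$, and the rest are units.
\end{thm}

The next statement combines the Tate conjecture for $K3$ surfaces~\cite{MP}, the Artin--Tate formula~\cite{Mil}, and the theorem of Liu, Lorenzini, and Raynaud~\cite{LLR}.

\begin{thm}\label{AT}
The polynomial $f_{\rm alg}$ is the characteristic polynomial of $F$ on $\NS(\bar X)$. The order of $\Br(X)$ is a square, and
\[q\prod_{\alpha\neq1}(1-\alpha)=|\Br(X)|\cdot|\det\NS(X)|,\]
where $\alpha$ runs through the eigenvalues of $F$ with multiplicities.
\end{thm}

We recognize quartics by the criterion of Saint-Donat.

\begin{thm}\cite{SD}\label{SD}
Let $h$ be an ample class with $h^2=4$ on a $K3$ surface over an algebraically closed field of characteristic different from $2$. If there is no divisor class $x$ with $x^2=0$ and $x\cdot h\in\{1,2\}$, then $h$ embeds the surface in $\PP^3$ as a quartic.
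\end{thm}

\subsection{Complex multiplication and good reduction}
Let $Y$ be a complex projective $K3$ surface, and let $T(Y)$ be the orthogonal complement of $\NS(Y)$ in $H^2(Y,\QQ(1))$. Suppose that $Y$ has \emph{complex multiplication} by $E$. This means that the Hodge endomorphisms of $T(Y)$ form a CM field $E$, and $\dim_ET(Y)=1$. We embed $E$ in $\CC$ by its action on $H^{2,0}(Y)$. An automorphism $\tau$ of $\CC$ induces an isometry $\tau_*:H^2(Y,\widehat\ZZ(1))\to H^2(Y^\tau,\widehat\ZZ(1))$.

\begin{thm}[Rizov~\cite{Ri}; see also~\cite{Va}]\label{CM}
The surface $Y$ is defined over $\overline\QQ$. Let $\tau\in\Aut(\CC/E)$, and let $s$ be a finite idele of $E$ that is sent to $\tau|_{E^{\rm ab}}$ by the reciprocity map. Then there is a Hodge isometry $\eta:T(Y)\to T(Y^\tau)$ such that $\tau_*=\eta\circ(s/\bar s)$ on $T(Y)\otimes\widehat\ZZ$.
\end{thm}

Of the two usual normalizations of the reciprocity map we take the one for which this formula holds. It will not matter which one it is.

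\begin{thm}\label{good}
Let $Y$ be a $K3$ surface with an ample class of square $4$ over a finite extension of $\breve\QQ_p$, where $p$ is odd. Suppose that its second $\ell$-adic cohomology is unramified for some $\ell\neq p$. Then, after a finite extension of the field, $Y$ is the generic fiber of a smooth proper algebraic space over the ring of integers, whose special fiber is a $K3$ surface.
\end{thm}

For $p\geq11$ this is due to Matsumoto~\cite{Mat}. For all odd $p$, Bragg and Yang~\cite[Theorem 8.10]{BY} deduced it from a case of the Hecke orbit conjecture, which was then proved by D'Addezio and van Hoften; see~\cite[Remark 1.2.2]{DvH}.

The theorem applies to surfaces with complex multiplication. Indeed, by Theorem~\ref{CM} the Galois representation on $H^2(Y,\QQ_\ell(1))$ is abelian over a large number field. By local class field theory, the inertia groups over $p$ then have finite image.

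\subsection{Lattices without short vectors}
The following lemma is a variant of the argument of Conway and Thompson~\cite[Chapter II, \S9]{MH}.

\begin{lemma}\label{Siegel}
There is an absolute constant $C_1$ with the following property. Let $P$ be an even definite lattice of rank $r\leq15$ with $|\det P|>C_1$. Suppose that $P_\ell$ has a unimodular orthogonal summand of rank $s_\ell$, where $s_2\geq4$ and $s_\ell\geq9$ for all odd $\ell$. Then the genus of $P$ contains a lattice without nonzero vectors $x$ such that $|x^2|\leq128$.
\end{lemma}
\begin{proof}
We may assume that $P$ is positive definite. By Siegel's theorem~\cite{Si}, the weighted average over the genus of the number of vectors of square $2m>0$ is
\[\frac{(2\pi)^{r/2}m^{r/2-1}}{\Gamma(r/2)\sqrt{\det P}}\prod_\ell\delta_\ell(m),\]
where
\[\delta_\ell(m)=\sum_{j\geq0}\ \sum_{t\in(\ZZ/\ell^j)^*}\ \ell^{-jr}\sum_{x\in P/\ell^jP}\exp\Bigl(\frac{2\pi i\,t(x^2/2-m)}{\ell^j}\Bigr).\]
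The normalized Gauss sum over $x$ is a product over the orthogonal summands of $P_\ell$, up to a root of unity. The unimodular summand, which is even, contributes a factor of absolute value $\ell^{-js_\ell/2}$. The other factor has absolute value at most $1$. Therefore $\delta_\ell(m)\leq(1-\ell^{1-s_\ell/2})^{-1}$, and $\prod_\ell\delta_\ell(m)\leq2\zeta(7/2)$. If $\det P$ is large, the sum of the averages for $1\leq m\leq64$ is less than $1$.
\end{proof}

\section{An obstruction near the Weil bounds}\label{SecObs}
In this section we prove the necessary conditions. They hold for every odd $q$.

\begin{thm}\label{necessary}
Let $X$ be a smooth quartic surface over $\FF_q$. Then $a=a(X)$ is admissible. If $a$ lies outside $[-19q,21q]$, then $J(b)$ contains a number $dy^2$ with $y\in\ZZ$.
\end{thm}

We begin with two estimates that will also be used later. For $0\leq b<q$ we have $J(b)\subset[0,64q]$, and the length of $J(b)$ is
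\begin{equation}\label{length}
\lambda(b)=\frac{4b^2}{3q}-\frac{b^3}{27q^2}\geq\frac{35b^2}{27q}.
\end{equation}
Next, for $t\geq0$ the interval $[t,t+2\sqrt{dt}+d]$ contains a number $dy^2$. Hence, for $d\in\{1,2\}$,
\begin{equation}\label{spacing}
[t,\ t+17\sqrt{dq}\,]\text{ contains a number }dy^2\text{ whenever }0\leq t\leq64q.
\end{equation}

The case $d=1$ of the next lemma is the square condition of Elsenhans and Jahnel~\cite{EJ}.

\begin{lemma}\label{square}
Suppose that $a(X)$ lies outside $[-19q,21q]$. Then there are $m\geq0$ and $\beta_1,\dots,\beta_m\in(0,4)$ with sum $b/q$ such that $g(x)=q\prod_i(x-\beta_i)$ has integer coefficients and $g(4)=dy^2$ for some $y\in\ZZ$.
\end{lemma}
\begin{proof}
Let $\alpha_1^{\pm1},\dots,\alpha_m^{\pm1}$ be the roots of $f_{\rm tr}$. Put $\eps=1$ if $d=1$ and $\eps=-1$ if $d=2$, and let $\beta_i=2-\eps(\alpha_i+\alpha_i^{-1})$. Then $g\in\ZZ[x]$ by Theorem~\ref{slopes}, and $g(4)=qf_{\rm tr}(-\eps)$.

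The hyperplane class $h$ is fixed by $F$. By~\eqref{bd}, $b/q$ is the sum of the numbers $1-\eps\alpha$ over the $21$ eigenvalues $\alpha$ of $F$ on $h^\perp$. The roots of unity contribute a non-negative integer to this sum, and the other eigenvalues contribute $\sum\beta_i$. Since $b<q$, all these roots of unity are equal to $\eps$, and $\sum\beta_i=b/q$.

Let $d=1$. Then $F$ acts trivially on $\NS(\bar X)$, so $X$ has the same N\'eron--Severi lattice over $\FF_q$ and over $\FF_{q^2}$. The left-hand sides of the formula in Theorem~\ref{AT} over these fields are $qf_{\rm tr}(1)$ and $q^2f_{\rm tr}(1)f_{\rm tr}(-1)$. Their ratio $g(4)$ is therefore a square.

Let $d=2$. Then $\NS(X)$ is an even lattice of rank one that contains $h$, so it equals $\ZZ h$. Theorem~\ref{AT} gives $2^{21-2m}g(4)=4|\Br(X)|$. Hence the integer $g(4)$ is twice a square.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{necessary}]
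One of the $22$ eigenvalues of $F$ is $1$, so $-20q\leq a\leq22q$. If $f_{\rm tr}=1$, then $q\mid a$. Otherwise, in the notation of Theorem~\ref{slopes}, we have $\ord_p(a)=0$ for $s=1$ and $\ord_p(a)\geq n/2$ for $s\geq2$. Thus $a$ is admissible.

Let $g$ be as in Lemma~\ref{square}. Suppose first that $m\leq3$, and put $\beta_i=0$ for $m<i\leq3$. The number
\[4^{3-m}g(4)=q(4-\beta_1)(4-\beta_2)(4-\beta_3)\]
is $d$ times a square. It is at least $16q(4-\sum\beta_i)$ and at most $q(4-\frac13\sum\beta_i)^3$. These two bounds are the endpoints of $J(b)$.

Suppose now that $m\geq4$. The integer $g(0)$ is nonzero and congruent to $g(4)$ modulo $4$. Hence $q\prod\beta_i=|g(0)|\geq d$. By the inequality of arithmetic and geometric means,
\begin{equation}\label{mbig}
b\geq mq(d/q)^{1/m}\geq4(dq^3)^{1/4}.
\end{equation}
Then $\lambda(b)>20\sqrt{dq}$ by~\eqref{length}, and $J(b)$ contains a number $dy^2$ by~\eqref{spacing}.
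\end{proof}

\begin{rem}
For $d=1$ we did not use the degree of $h$. Thus the gaps near the upper bound are gaps for all $K3$ surfaces over $\FF_q$.
\end{rem}

\begin{rem}\label{margin}
Let $a\in\A(q)$ and $b<4(dq^3)^{1/4}$. Suppose that $J(b)$ contains only one number of the form $dy^2$, and that $y$ is odd. By~\eqref{mbig} we have $m\leq3$, and $m=3$ because $4\nmid dy^2$. Write $g=qx^3-bx^2+cx-e$. Then $1\leq e\leq c$, and $c^2\geq3be$ by Newton's inequality. It follows that
\[dy^2-16(4q-b)=4c-e\geq3\sqrt{3b}.\]
Taking $b$ of order $q^{3/4}$, we see that the exponent $3/8$ in Theorem~\ref{main2}.(3) cannot be lowered.
\end{rem}

\section{Quartic surfaces from isometries}\label{SecRed}
The proof of Theorem~\ref{necessary} suggests looking for surfaces with $\deg f_{\rm tr}=6$.

\begin{deff}\label{suitable}
A polynomial $g=qx^3-bx^2+cx-e\in\ZZ[x]$ is \emph{suitable} if
\begin{enumerate}
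\item[(S1)] $g$ is irreducible over $\QQ$ and has three roots in the interval $(0,4)$;
\item[(S2)] $g$ is nonzero modulo $p$, and its non-integral roots in $\overline\QQ_p$ are conjugate over $\QQ_p$;
\item[(S3)] $p^2\nmid e$.
\end{enumerate}
We put $f_g(x)=-q^{-1}x^3g(2-x-x^{-1})$.
\end{deff}

Let $g$ be suitable. By (S1), $f_g$ is a monic irreducible polynomial of degree $6$ whose roots lie on the unit circle. A root $\gamma$ generates a CM field $E$, and $\bar\gamma=\gamma^{-1}$. The map $\alpha\mapsto2-\alpha-\alpha^{-1}$ is a bijection from the roots of $f_g$ in $\overline\QQ_p$ of positive valuation to the non-integral roots of $g$, and it changes the sign of the valuation. By the Newton polygon of $g$, the product of the latter roots has valuation $-n$. Hence, by (S2), there is exactly one place $\p$ of $E$ at which $\gamma$ has positive valuation, and
\begin{equation}\label{norm}
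\ord_p\bigl(N_{E_\p/\QQ_p}(\gamma)\bigr)=n.
\end{equation}
At all finite places other than $\p$ and $\bar\p$ the element $\gamma$ is a unit.

Let $\gamma$ be an automorphism of a finite-dimensional $\QQ$-vector space $V$. Then $V\otimes\QQ_p=V_0\oplus V_+\oplus V_-$, where the eigenvalues of $\gamma$ on the summands have zero, positive, and negative valuation respectively. We denote by $\gamma_p$ the automorphism that equals $\gamma$ on $V_0$ and the identity on $V_+\oplus V_-$. For $\ell\neq p$ we put $\gamma_\ell=\gamma$.

\begin{prop}\label{realize}
Let $\Lambda$ be a $K3$ lattice, $\gamma$ an isometry of $\Lambda\otimes\QQ$, and $T\subset\Lambda\otimes\QQ$ a $\gamma$-invariant subspace of signature $(2,4)$. Put $N=\Lambda\cap T^\perp$. Let $h\in N$ satisfy $h^2=4$ and $\gamma h=\eps h$, where $\eps=\pm1$. Assume that
\begin{enumerate}
\item the characteristic polynomial of $\gamma$ on $T$ is $f_g$ for a suitable $g$, and $\gamma^2=1$ on $N$;
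\item $\gamma_\ell$ preserves $\Lambda_\ell$ for every prime $\ell$, including $p$;
\item $p^2\nmid\det N$;
\item there is no $x\in N$ with $(x^2,x\cdot h)\in\{(-2,0),(0,1),(0,2)\}$.
\end{enumerate}
Then there is a smooth quartic surface $X\subset\PP^3$ over $\FF_q$ such that $F$ and $\eps\gamma$ have the same characteristic polynomial.
\end{prop}
\begin{proof}
\emph{Step 1: a complex surface.}
The space $T$ has dimension one over $E=\QQ[\gamma|_T]$. The space $T\otimes\RR$ is an orthogonal sum of three definite $\gamma$-invariant planes, and exactly one of them is positive. Let $\omega$ be an eigenvector of $\gamma$ in the complexification of this plane. Then $\omega^2=0$ and $\omega\cdot\bar\omega>0$. Since $T$ is a simple $E$-module, $\Lambda\cap\omega^\perp=N$.

By the surjectivity of the period map, there is a complex $K3$ surface $Y$ with $H^2(Y,\ZZ(1))=\Lambda$ and period $\omega$. We have $\NS(Y)=N$. By $(4)$, after changing the identification by a sign and by reflections in $(-2)$-classes of $N$, we may assume that $h$ is ample. The surface $Y$ has complex multiplication by $E$, and we regard it as a surface over $\overline\QQ\subset\CC$.

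\emph{Step 2: a semilinear automorphism.}
Choose an embedding $\overline\QQ\subset\overline\QQ_p$ that induces $\p$ on $E$. Let $\tau$ be an element of the Weil group of $E_\p$ that corresponds to $\gamma\in E_\p^*$ under the reciprocity map. By~\eqref{norm}, $\tau$ acts on $\overline\FF_p$ as $x\mapsto x^q$ or as its inverse. Restrict $\tau$ to $\overline\QQ$ and extend it to $\CC$. We apply Theorem~\ref{CM} to the idele $s$ that equals $\gamma$ at $\p$ and $1$ elsewhere. The idele $s/\bar s$ equals $\gamma$ at $\p$ and $\bar\p$, and $1$ elsewhere.

Let $s/\bar s$ act trivially on $N$, and extend $\eta$ by $\tau_*$ on $N$. We get a Hodge isometry
\[\eps\eta\gamma:H^2(Y,\QQ(1))\to H^2(Y^\tau,\QQ(1)).\]
Its adelic form is $\eps\tau_*(s/\bar s)^{-1}\gamma$, so its $\ell$-adic component is $\eps\tau_*\gamma_\ell$ for every prime $\ell$. By $(2)$ it is an isometry of the integral lattices. It sends $h$ to the ample class $\tau_*h$. By the Torelli theorem it comes from an isomorphism $\iota:Y\to Y^\tau$, which is defined over $\overline\QQ$. Let $\psi$ be the composition of $\iota$ with the projection $Y^\tau\to Y$. This is a $\tau$-semilinear automorphism of $Y$. It preserves $h$ and acts on $H^2(Y,\QQ_\ell(1))$ as $(\eps\gamma)^{-1}$ for $\ell\neq p$.

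\emph{Step 3: the reduction.}
By Theorem~\ref{good}, $Y$ has a smooth proper model $\Y$ over the ring of integers $R$ of a finite extension of $\breve\QQ_p$. We enlarge $R$ so that it is stable under the continuous extension of $\tau$, and so that $\iota$ and all line bundles on $Y$ are defined over its fraction field. Let $Y_0$ be the special fiber. Specialization identifies $H^2(Y_0,\ZZ_\ell(1))$ with $\Lambda_\ell$ for $\ell\neq p$ and embeds $N$ in $\NS(Y_0)$.

We claim that $\NS(Y_0)=N$. The graph of $\iota$ specializes to an algebraic cycle on $Y_0\times Y_0^\tau$ with the same cohomology class. Therefore the action of $\psi$ on cohomology maps $\NS(Y_0)$ to itself, and its eigenvalues on $\NS(Y_0)\otimes\QQ_\ell$ are algebraic integers. No root of $f_g$ is an algebraic integer, so $\NS(Y_0)\subset N\otimes\QQ_\ell$. Thus $N$ has finite index in $\NS(Y_0)$. This index is a power of $p$, because $N_\ell$ is primitive in $\Lambda_\ell$. Its square divides $\det N$, and the claim follows from $(3)$.

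The class $h$ is effective on $Y_0$, and $h^2>0$. Let $x\in N$ be the class of a $(-2)$-curve on $Y_0$. One of $\pm x$ is effective on $Y$. It is $x$, since effective classes specialize to effective classes. Hence $x\cdot h>0$. It follows that $h$ is ample on $Y_0$, and $\Y$ is projective. By $(4)$ and Theorem~\ref{SD}, $h$ embeds $Y_0$ as a quartic.

\emph{Step 4: descent.}
By the theorem of Matsusaka and Mumford~\cite[Theorem 2]{MM}, an isomorphism between the polarized generic fibers of smooth polarized families over $R$ extends if the special fibers are not ruled. Thus $\iota$ extends to $\Y$, and $\psi$ induces a semilinear automorphism $\psi_0$ of $Y_0$ that preserves $h$. Replacing $\psi_0$ by its inverse if necessary, we may assume that it acts on $\overline\FF_p$ by $x\mapsto x^q$.

An isomorphism $\psi_0^*\mathcal O(h)\cong\mathcal O(h)$ gives a $q$-semilinear bijection of $H^0(Y_0,\mathcal O(h))$. By Lang's theorem this space has a basis of fixed vectors. In these coordinates the quartic $Y_0$ is stable under raising coefficients to the $q$-th power. Therefore $Y_0=\bar X$ for a smooth quartic $X$ over $\FF_q$, and $\psi_0$ is the arithmetic Frobenius. We obtain $F=(\eps\gamma)^{\pm1}$. An isometry and its inverse have the same characteristic polynomial, and the proposition follows.
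\end{proof}

\section{A construction of isometries}\label{SecIso}
In this section we show that for suitable polynomials with large constant term the square condition is the only obstruction. We need four constructions, indexed by $k\in\{0,1,5,6\}$. Each starts from a unimodular lattice $W$ of rank $k+1$, whose form we denote by $(\ ,\ )$, a primitive vector $v\in W$ with $(v,v)=-d_k<0$, and a sign $\eps_k$.

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|c|}
\hline
$k$ & $W$ & $v$ & $d_k$ & $\eps_k$\\
\hline
$0$ & $\langle-1\rangle$ & a generator & $1$ & $1$\\
$1$ & $U$ & $(1,-1)$ & $2$ & $-1$\\
$5$ & $\langle-1\rangle^6$ & see below & bounded & $1$\\
$6$ & $U\oplus\langle-1\rangle^5$ & see below & bounded & $-1$\\
\hline
\end{tabular}
\end{center}

For $k=1,6$ we put $h=(1,1)\in U$, so that $(h,h)=2$. Let $L=W$ for $k=5$, and $L=h^\perp=\langle-2\rangle\oplus\langle-1\rangle^5$ for $k=6$. In the orthogonal basis of $L$ we take
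\[v=(1,20,20^2,20^3,20^4,20^5+j),\]
where $j\in\{0,1,2\}$ is chosen so that $p\nmid d_k$. This is possible because $d_k$ is a monic quadratic polynomial in $j$. Thus $d_k$ is prime to $p$ and bounded independently of $p$. If $x\in L$ and $0<|(x,x)|\leq64$, then the coordinates of $x$ are at most $8$ in absolute value, and the last nonzero one dominates in $(x,v)$. Hence
\begin{equation}\label{noshort}
(x,v)\neq0\quad\text{for all }x\in L\text{ with }0<|(x,x)|\leq64.
\end{equation}

\begin{thm}\label{construction}
Let $k\in\{0,1,5,6\}$, and let $g=qx^3-bx^2+cx-e$ be a suitable polynomial with $e>C_1$. Suppose that $g(4)=d_ky^2$, where $y$ is an integer, and that $y$ is odd if $k\geq5$. Then there is a smooth quartic surface $X$ over $\FF_q$ such that the characteristic polynomial of $\eps_kF$ is $(x-1)^{16-k}(x+1)^kf_g(x)$. In particular,
\[a(X)=\eps_k\bigl((22-2k)q-b\bigr).\]
\end{thm}

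We fix $k$, $g$, and $y$ as in the theorem and write $d=d_k$. Define integers $r_1,r_2,r_3$ by
\[g(4-z)=dy^2+r_1z+r_2z^2+r_3z^3.\]
Let $M=W\oplus\ZZ u_2\oplus\dots\oplus\ZZ u_6$. We define an integral bilinear form $B$ on $M$, which is not symmetric. On $W$ it is the form $(\ ,\ )$. For $w\in W$ we put $B(w,u_2)=y(w,v)$, and all other values $B(w,u_i)$ and $B(u_i,w)$ are zero. Finally, put $u_1=-v/d\in W\otimes\QQ$, so that $(u_1,v)=1$. The remaining values are given by the matrix
\begin{equation}\label{matrix}
\bigl(B(u_i,u_j)\bigr)_{1\leq i,j\leq6}=
\begin{pmatrix}
-1/d&y&0&0&0&0\\
0&r_1&1&0&0&0\\
0&1&0&1&0&0\\
0&0&0&r_2&1&0\\
0&0&0&1&0&1\\
0&0&0&0&0&r_3
\end{pmatrix}.
\end{equation}
We make $M$ an even lattice by the formula $x\cdot x'=B(x,x')+B(x',x)$. For $k=1,6$ we then have $h^2=4$.

Let $K$ be the orthogonal complement of $v$ in $W$, and let $T$ be the $\QQ$-span of $u_1,\dots,u_6$. Then $M\otimes\QQ=(K\otimes\QQ)\oplus T$, and $B$ is block diagonal in this decomposition. We also write $B$ for the matrix of the form in a basis of $M$.

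\begin{lemma}\label{charpoly}
We have $\det(xB+B^t)=\pm q(x+1)^kf_g(x)$. In particular, $\det B=\pm q$ and $\det M=\pm2^ke$. The map $\gamma=-B^{-1}B^t$ is an isometry of $M\otimes\QQ$. It acts as $-1$ on $K$, and it preserves $T$ with characteristic polynomial $f_g$. The signature of $T$ is $(2,4)$.
\end{lemma}
\begin{proof}
Since $W$ is unimodular and $v$ is primitive, the form $(\ ,\ )$ has determinant $\pm d$ on $K$, and there is $w_1\in W$ with $(w_1,v)=1$. We have $W=K\oplus\ZZ w_1$ and $w_1-u_1\in K\otimes\QQ$. So we may compute the determinant using a basis of $K$ together with $u_1,\dots,u_6$. The block $K$ contributes $\pm d(x+1)^k$.

The block $T$ of $xB+B^t$ is tridiagonal, with diagonal
\[(x+1)\cdot(-1/d,\ r_1,\ 0,\ r_2,\ 0,\ r_3).\]
The products of the entries in positions $(i,i+1)$ and $(i+1,i)$ are $xy^2$, $(x+1)^2$, $x$, $(x+1)^2$, $x$. A permutation contributes to the determinant only if it is a product of disjoint adjacent transpositions that moves $3$ and $5$. There are four of them: $(12)(34)(56)$, $(34)(56)$, $(23)(56)$, and $(23)(45)$. With $z=(x+1)^2/x$, their contributions add up to
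\[-\frac{x^3}{d}\bigl(dy^2+r_1z+r_2z^2+r_3z^3\bigr)=-\frac{x^3}{d}\,g(2-x-x^{-1})=\frac qd\,f_g(x).\]
This proves the first formula. The next two follow from it, since $qf_g(1)=e$.

One checks directly that $\gamma^tB\gamma=B$. Hence $\gamma$ preserves both $B$ and the symmetric form. The map $\gamma$ respects the two blocks, $B$ is symmetric on $K$, and $x-\gamma=B^{-1}(xB+B^t)$. This gives the statements on the action of $\gamma$.

The roots of $f_g$ are distinct, non-real, and of absolute value $1$. Therefore $T\otimes\RR$ is an orthogonal sum of definite planes, and its positive index is even. This index is at least $2$, because $u_3$ and $u_5$ span a totally isotropic plane. It is at most $3$, because $u_1,u_3,u_5$ span a negative semidefinite subspace. So it equals $2$.
\end{proof}

\begin{lemma}\label{integral}
For every prime $\ell$ we have $(\gamma_\ell-1)M_\ell^*\subset M_\ell$.
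\end{lemma}
\begin{proof}
In coordinates $M^*=(B+B^t)^{-1}M$, and
\begin{equation}\label{Wall}
(\gamma-1)(B+B^t)^{-1}=-B^{-1}.
\end{equation}
Since $\det B=\pm q$, this proves the lemma for $\ell\neq p$.

By (S2), the polynomial $\det(xB+B^t)$ is nonzero modulo $p$. Hence the ring of integers $O$ of some finite unramified extension of $\QQ_p$ contains a unit $t$ such that $tB+B^t$ is invertible over $O$. The map $(t-\gamma)^{-1}=(tB+B^t)^{-1}B$ preserves $M\otimes O$. Its eigenvalues reduce to $0$ on $V_-$, to $t^{-1}$ on $V_+$, and to neither of these on $V_0$. By Hensel's lemma, the projections onto these three subspaces preserve $M\otimes O$. Thus $M_p=M_0\oplus M_+\oplus M_-$, where the summands are the intersections of $M_p$ with $V_0$, $V_+$, and $V_-$.

Since $\gamma$ preserves $B$, the form $B$ is block diagonal with respect to $M_0$ and $M_+\oplus M_-$. The determinant of $xB+B^t$ on $M_0$ divides $\det(xB+B^t)$ in $\ZZ_p[x]$, so it is nonzero modulo $p$. It is also the product of $\det(B|_{M_0})$ and a monic polynomial over $\ZZ_p$. Therefore $\det(B|_{M_0})$ is a unit, and~\eqref{Wall} gives $(\gamma-1)M_0^*\subset M_0$. On the other block $\gamma_p-1$ vanishes.
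\end{proof}

\begin{proof}[Proof of Theorem~\ref{construction}]
For $k=1,6$ put $M'=M$. For $k=0,5$ let $M'$ be the orthogonal sum of $M$ and $\ZZ h$, where $h$ is a new vector with $h^2=4$. By Lemma~\ref{charpoly}, the signature of $M'$ is $(3,4)$ for $k\leq1$ and $(3,9)$ for $k\geq5$. Put $r=15$ in the first case and $r=10$ in the second.

We bound the number of generators of the discriminant group of $M'$. The vectors $u_3,\dots,u_6$ span a lattice of determinant $1$ that is orthogonal to $W$. The form of $M$ restricted to $W$ is twice a unimodular form. Hence for odd $\ell$ the lattice $M'_\ell$ has a unimodular sublattice of corank one, and its discriminant group is cyclic. For $\ell=2$ and $k\leq1$, the same four vectors show that there are at most $3$ generators. For $k\geq5$ the number $y$ is odd, so the Gram determinant of $w_1,u_2,\dots,u_6$ is odd, and there are at most $6$ generators.

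In all cases there are fewer than $r$ generators. By a theorem of Nikulin~\cite[Corollary 1.10.2]{Ni}, there is an even negative definite lattice $P$ of rank $r$ whose discriminant form is opposite to that of $M'$. The required congruence on signatures holds because $M'\oplus P$ is to have signature $(3,19)$. We have $|\det P|\geq e>C_1$, and the bounds above show that $P$ satisfies the assumptions of Lemma~\ref{Siegel}. Lattices in one genus have isomorphic discriminant forms, so we may assume that $P$ has no nonzero vectors with $|x^2|\leq128$.

Gluing the discriminant groups gives a $K3$ lattice $\Lambda\subset M'^*\oplus P^*$ that contains $M'$ and $P$ as primitive sublattices. Extend $\gamma$ to $\Lambda\otimes\QQ$ by the identity on the orthogonal complement of $M$. Then $\gamma h=\eps_kh$, and the characteristic polynomial of $\gamma$ is $(x-1)^{16-k}(x+1)^kf_g(x)$.

We check the assumptions of Proposition~\ref{realize}. Assumption $(1)$ holds by Lemma~\ref{charpoly}, and $(2)$ holds by Lemma~\ref{integral}. For $(3)$, note that $\det N=\pm\det(\Lambda\cap T)=\pm\det(M\cap T)$. Since $p\nmid2d$, the lattice $K_p$ is unimodular, and $M_p=K_p\oplus(M\cap T)_p$. Therefore $\ord_p(\det N)=\ord_p(e)\leq1$.

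Suppose that $x\in N$ violates $(4)$. The vector $x'=4x-(x\cdot h)h$ lies in $N\cap h^\perp$, and $x'^2\in\{-32,-4,-16\}$. Over $\QQ$ the lattice $N\cap h^\perp$ is the orthogonal sum of the negative definite lattices $P$ and $K'=K\cap h^\perp$, on which $\gamma$ acts as $1$ and $-1$ respectively. Both are primitive in $\Lambda$, and $\gamma$ preserves $N$ by $(2)$. Hence
\[x'+\gamma x'\in P,\qquad x'-\gamma x'\in K'.\]
The squares of these two vectors add up to $4x'^2\geq-128$. The first vector vanishes by the choice of $P$. The second vanishes as well: for $k\leq1$ we have $K'=0$, and for $k\geq5$ we apply~\eqref{noshort}. Thus $x'=0$, a contradiction.

Proposition~\ref{realize} now gives the surface $X$. The formula for $a(X)$ holds because the sum of the roots of $f_g$ is $6-b/q$.
\end{proof}

\section{Traces of Frobenius}\label{SecTr}
\subsection{Suitable polynomials with a given trace}
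Fix integers $b$, $d$, and $y$. The polynomials $qx^3-bx^2+cx-e$ that take the value $dy^2$ at $x=4$ form the family
\[g_c(x)=qx^3-bx^2+cx-e_c,\qquad e_c=64q-16b+4c-dy^2.\]
Note that $g_c-g_{c'}=(c-c')(x-4)$.

\begin{lemma}\label{sieve}
There is an absolute constant $C_2$ with the following property. Suppose that $p\nmid b$ or $q\mid b^2$. Let $I$ be a set of $H$ consecutive integers such that $g_c$ has three roots in $(0,4)$ for all $c\in I$. Assume that $H\geq C_2$, and that $H\geq C_2q^{5/36}$ if $q$ is a square and $p\mid b$. Then $g_c$ is suitable for some $c\in I$.
\end{lemma}
\begin{proof}
We first show that (S2) holds for at least $H/4$ values of $c$. If $p\nmid b$, then every $g_c$ has exactly one non-integral root, and (S2) holds.

Let $q\mid b^2$. If $p\nmid c$, then $g_c$ has exactly two non-integral roots, both of valuation $-n/2$. For odd $n$ they are conjugate, and this gives at least $2H/3-1$ values of $c$. For even $n$ we have
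\[\sqrt q\,g_c(x/\sqrt q)\equiv x\Bigl(x^2-\frac b{\sqrt q}\,x+c\Bigr)\pmod p.\]
Hence (S2) holds whenever $b^2/q-4c$ is a quadratic non-residue modulo $p$. Burgess~\cite{Bu} proved that, for fixed $\delta>0$, the sum of the Legendre symbol over any $H>p^{1/4+\delta}$ consecutive integers is $o(H)$ as $p\to\infty$. In our case $H\geq C_2p^{5/18}$, and the sum is also trivially at most $p$ in absolute value. So for large $C_2$ the sum of the Legendre symbols of $b^2/q-4c$ over $I$ is at most $H/12$ in absolute value. At most $H/3+1$ of these symbols vanish. Therefore at least $7H/24-1/2\geq H/4$ of them equal $-1$.

Condition (S3) fails for at most $H/9+1$ values of $c$.

Finally, suppose that $g_c$ satisfies (S2) and is reducible over $\QQ$. Its non-integral $p$-adic roots belong to one irreducible factor, and all its roots are integral away from $p$. Hence $g_c$ has a root that is an algebraic integer of degree at most $2$ with all conjugates in $(0,4)$. There are finitely many such algebraic integers, and each is a root of $g_c$ for at most one $c$. Thus at least $H/4-H/9-O(1)$ of the polynomials are suitable.
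\end{proof}

\begin{lemma}\label{realroots}
Let $0<b<q$, and suppose that $dy^2$ lies in $J(b)$ at distance at least $\Delta>0$ from both endpoints. Put
\[H=\min\Bigl\{\frac{\Delta^2}{3888\,b},\ \frac{(\Delta/12)^{3/2}}{\sqrt q}\Bigr\}.\]
Then there is an open interval of length $H$ such that, for all real $c$ in it, $g_c$ has three roots in $(0,4)$ and $e_c>23H$.
\end{lemma}
\begin{proof}
Consider $g^*=q(x-\mu)^2(x-\nu)$, where $2\mu+\nu=b/q$. As $\mu$ goes from $0$ to $b/(3q)$, the value $g^*(4)$ goes from the left endpoint of $J(b)$ to the right one. We can therefore choose $0<\mu<\nu<1$ with $g^*(4)=dy^2$. Then $g^*=g_{c^*}$ for a real number $c^*$.

Put $\xi=(\nu-\mu)/3$. Computing the distances from $g^*(4)$ to the two endpoints, we get
\[\Delta\leq q(4\mu^2+8\mu\nu-\mu^2\nu)\leq12q\mu\nu,\qquad
\Delta\leq q\xi^2\Bigl(12-\frac bq+2\xi\Bigr)\leq12q\xi^2.\]
Since $q\nu\leq b$, it follows that $q\mu^2\nu\geq\Delta^2/(144b)\geq27H$ and $q\xi^3\geq H$.

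Let $c=c^*-t$, where $0<t<H$. Then $g_c=g^*+t(4-x)$, and
\[g_c(0)<-23H,\quad g_c(\mu)>0,\quad g_c(\mu+2\xi)<-4q\xi^3+4H\leq0,\quad g_c(\nu)>0.\]
Thus $g_c$ has three roots in $(0,\nu)$.
\end{proof}

\subsection{Proofs of the main theorems}
In what follows $b\equiv\pm a\pmod q$. Hence, for admissible $a$, either $p\nmid b$ or $q\mid b^2$.

\begin{proof}[Proof of Theorem~\ref{main2}]
Part $(2)$ is contained in Theorem~\ref{necessary}.

We prove $(1)$. As $b$ runs through $[q,11q]$, the number $\eps_k((22-2k)q-b)$ runs through the following intervals.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|}
\hline
$k=1$ & $k=6$ & $k=5$ & $k=0$\\
\hline
$[-19q,-9q]$ & $[-9q,q]$ & $[q,11q]$ & $[11q,21q]$\\
\hline
\end{tabular}
\end{center}
Choose $k$ and $b\in[q,11q]$ that give $a$. Let $g^*=qx^3-bx^2+c^*x-e^*$ be the real polynomial with roots $b/(3q)$ and $b/(3q)\pm1/4$. These roots lie in $[1/12,47/12]$. By compactness there is an absolute constant $\theta>0$ such that, after any change of $c^*$ and $e^*$ by at most $\theta q$, the polynomial still has three roots in $(1/24,4)$.

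Since $0<g^*(4)<64q$ and $d_k$ is bounded, there is an odd $y$ with $d_ky^2=g^*(4)+O(\sqrt q)$. Consider the family $g_c$ for $b$, $d_k$, and $y$. If $|c-c^*|\leq\theta q/8$ and $q$ is large, then $|e_c-e^*|\leq\theta q$. For these $c$ the polynomial $g_c$ has three roots in $(1/24,4)$, and $e_c>q/24^3>C_1$. By Lemma~\ref{sieve} one of these polynomials is suitable, and Theorem~\ref{construction} gives $a\in\A(q)$.

We prove $(3)$. Take $k=d-1$, so that $d_k=d$ and $a=\eps_k((22-2k)q-b)$. Since $J(b)$ has positive length, $b>0$. Suppose that $b\leq10q^{3/4}$. Lemma~\ref{realroots} with $\Delta=Cq^\kappa$ gives
\[H\geq\min\Bigl\{\frac{C^2}{38880}\,q^{2\kappa-3/4},\ \Bigl(\frac C{12}\Bigr)^{3/2}q^{(3\kappa-1)/2}\Bigr\}.\]
The two exponents of $q$ are $0$ and $1/16$ for $\kappa=3/8$, and they are $5/36$ and $1/6$ for $\kappa=4/9$.

Suppose that $b>10q^{3/4}$. Then $\lambda(b)\geq b^2/q>100\sqrt q$. By~\eqref{spacing}, the middle half of $J(b)$ contains a number $dy^2$. We use this $y$ and take $\Delta=b^2/(4q)$ in Lemma~\ref{realroots}. This gives $H\geq q^{1/4}/63$.

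In both cases, for large $C$ the interval of Lemma~\ref{realroots} contains enough integers for Lemma~\ref{sieve}, and $e_c>C_1$ on it. Theorem~\ref{construction} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
The first assertion is contained in Theorem~\ref{necessary}. The previous proof shows that, for large $q$, an admissible $a$ can be missing from $\A(q)$ only if it is within $10q^{3/4}$ of a Weil bound. Fix $d\in\{1,2\}$, let $0\leq b\leq10q^{3/4}$, and put $b_0=(144dq^3)^{1/4}$. In this range
\[\lambda(b)=16\sqrt{dq}\,(b/b_0)^2+O(q^{1/4}),\]
and consecutive numbers $dy^2$ of size $64q+O(q^{3/4})$ differ by $16\sqrt{dq}+O(q^{1/4})$.

If $b\geq b_0+q^{7/10}$, then $\lambda(b)$ exceeds this spacing by at least a positive constant times $q^{9/20}$. Since $9/20>4/9$, Theorem~\ref{main2}.(3) applies for large $q$. This proves $(1)$.

Put $t_y=4q-dy^2/16$ for $y>0$. Then $dy^2\in J(b)$ if and only if $0\leq16(b-t_y)\leq\lambda(b)$. The points $t_y$ cut our range into $O(q^{1/4})$ blocks $[t_y,t_{y-1})$ of length $\sqrt{dq}+O(q^{1/4})$. On each block $\lambda$ varies by $O(q^{1/4})$. If $b$ lies in the block $[t_y,t_{y-1})$, then $dy^2$ is the least number of this form that is not less than the left endpoint of $J(b)$. For $b$ prime to $p$ in this block, Theorem~\ref{main2} therefore gives
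\begin{align*}
a\in\A(q)&\quad\text{if}\quad C_3q^{3/8}\leq b-t_y\leq\sqrt{dq}\,(t_y/b_0)^2-C_3q^{3/8},\\
a\notin\A(q)&\quad\text{if}\quad b-t_y\geq\sqrt{dq}\,(t_y/b_0)^2+C_3q^{1/4},
\end{align*}
where $C_3$ is an absolute constant.

Choose a block with $C_4\sqrt q\leq b_0-t_y\leq(C_4+2)\sqrt q$, where $C_4$ is a large absolute constant. The second condition holds on a subinterval of this block of length at least $q^{1/4}$. This subinterval contains an integer prime to $p$, and $(2)$ follows.

Finally, a full block contains
\[\Bigl(1-\frac1p\Bigr)\sqrt{dq}\,\max\bigl\{0,\ 1-(t_y/b_0)^2\bigr\}+O(q^{3/8})\]
missing values prime to $p$. The two incomplete blocks contribute $O(\sqrt q)$. The admissible multiples of $p$ are at least $\sqrt q$ apart, so they contribute $O(q^{1/4})$. Summing over the blocks, we find that the number of missing values is
\[\Bigl(1-\frac1p\Bigr)\int_0^{b_0}\Bigl(1-\frac{t^2}{b_0^2}\Bigr)\,\mathrm{d}t+O(q^{5/8})=\frac23\Bigl(1-\frac1p\Bigr)b_0+O(q^{5/8}).\]
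Since $\frac23b_0=\frac4{\sqrt3}\,d^{1/4}q^{3/4}$, the sum over $d=1,2$ gives $(3)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main3}]
The values $-19\leq t\leq21$ occur by Theorem~\ref{main2}.(1). The only other admissible values are $t=22$ and $t=-20$. For them $b=0$, and $J(0)$ is the single point $64q$. Since $q$ is odd, $64q=dy^2$ is possible only if $d=1$ and $q$ is a square.
\end{proof}

\begin{question}
What is the least $C$ for which Theorem~\ref{main2}.(1) holds? Does Theorem~\ref{main1} remain true for $p=2$?
\end{question}

\end{document}
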